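\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{quest}[theorem]{Question}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\Delta}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\wh}{\widehat}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Nondeformability of complete intersections]{Nondeformability of smooth complete intersections}
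\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Global nondeformability, complete intersection, Fano manifold, cubic hypersurface, Moishezon manifold}
\subjclass[2020]{32G05, 14D15, 14M10, 14J45}

\begin{document}

\begin{abstract}
Smooth complete intersections of dimension at least three, in ordinary
or weighted projective spaces, are globally nondeformable: if all
noncentral fibers of a smooth family over a disk are biholomorphic to
one such manifold, then so is the central fiber. No K\"ahler hypothesis
is imposed. We also prove that every deformation in the large of a
smooth cubic hypersurface of dimension at least three is a smooth cubic
hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

A smooth family is a proper holomorphic submersion with connected
fibers. Unless stated otherwise, its base is a disk $\D\subset\C$
around $0$, and we write
\[
\pi:\X\longrightarrow\D,\qquad X_t=\pi^{-1}(t),\qquad n=\dim X_t.
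\]
Neither $\X$ nor $X_0$ is assumed to be K\"ahler. The following problem
is due to Siu.

\begin{quest}\label{q:siu}
Let $S$ be a compact complex manifold. If a smooth family satisfies
$X_t\simeq S$ for all $t\ne0$, is $X_0\simeq S$?
\end{quest}

When the answer is always affirmative, $S$ is called \emph{globally
nondeformable}. Li \cite[Theorem~1.2]{Li} recently showed that every
Moishezon manifold with $\kappa(S)\ge0$ has this property, and Rao--Wang
\cite{RW} treated non-ruled manifolds in families of K\"ahler manifolds.
These results do not reach ruled manifolds, for which the answer can be
negative, and for most Fano hypersurfaces of small degree it is a hard
problem to decide whether they are ruled. Siu \cite{Siu} settled
Question~\ref{q:siu} for hypersurfaces of degree one, and Hwang
\cite{Hwang} for degree two. The rigidity theorems of Hwang--Mok
\cite{HM1,HM2} for rational homogeneous spaces require the family to be
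K\"ahler. Benoist \cite{Benoist} proved that the moduli stack of smooth
complete intersections other than quadrics is separated; this answers
the question when $X_0$ is known in advance to be a complete intersection
of the same type.

Our main result extends the theorems of Siu and Hwang to every degree
and every codimension. Weighted complete intersections, defined at the
end of this section, are allowed.

\begin{theorem}\label{thm:main}
Let $\pi:\X\to\D$ be a smooth family, and let $S$ be a smooth weighted
complete intersection of dimension $n\ge3$. If $X_t\simeq S$ for all
$t\ne0$, then $X_0\simeq S$.
\end{theorem}

\begin{example}\label{ex:surfaces}
The bound on $n$ is sharp. The quadric surface specializes to the
Hirzebruch surface $\mathbb F_2$. A smooth cubic surface, or a smooth
intersection of two quadrics in $\PP^4$, is the blow-up of $\PP^2$ at
$r=6$, respectively $r=5$, points. In suitable affine coordinates these
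are $(a_i,b_i)$ with distinct $a_i$. Blow up $\PP^2\times\D$ along the
sections $(a_i,tb_i)$. Every noncentral fiber is the given surface,
whereas the central fiber contains a curve of self-intersection $1-r$.
\end{example}

\begin{corollary}\label{cor:classification}
A smooth complete intersection of positive dimension in a projective
space is globally nondeformable if and only if it is not a quadric
surface, a cubic surface, or an intersection of two quadrics in $\PP^4$.
\end{corollary}

For cubics the method determines the whole deformation class.

\begin{theorem}\label{thm:cubic}
If one fiber of a smooth family over a connected complex manifold is a
smooth cubic hypersurface of dimension $n\ge3$, then every fiber is a
smooth cubic hypersurface.
\end{theorem}

The threefold case was studied by Nakamura \cite{Nakamura}, and for
projective families the statement follows from Fujita's classification
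of del Pezzo manifolds \cite{Fujita}. Its analogue fails in every
composite degree, by examples of Mori \cite{Mori}; see \cite{OS} for
projective limits in degrees five and seven.

A weighted complete intersection which is not Fano has $\kappa\ge0$ and
is covered by Li's theorem. In the Fano case we deduce
Theorem~\ref{thm:main} from a statement in which the noncentral fibers
may vary.

\begin{theorem}\label{thm:relative}
Let $(S_t)_{t\in\D}$ be a family of smooth Fano weighted complete
intersections of dimension $n\ge3$, and let $\pi:\X\to\D$ be a smooth
family with $X_t\simeq S_t$ for all $t\ne0$. Then $X_0$ is a smooth
weighted complete intersection with the same weights and degrees. If all
weights equal one, then $X_0\simeq S_0$.
\end{theorem}

The proof has two steps. The homogeneous coordinates of the noncentral
fibers extend to sections of line bundles on $\X$, but on $X_0$ they may
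have base points and an image of small dimension. We replace the missing
ambient space by a formal thickening of the cone over $\X$, made of
rescaled Taylor series. First, Proposition~\ref{prop:criterion} shows
that if this thickening is smooth, and a rescaled constant vector field
agrees with the Euler field at a single point, then a meromorphic change
of coordinates embeds all of $\X$. Second,
Proposition~\ref{prop:construction} verifies these two conditions. Since
the conormal bundle of the cone is trivial, the only obstructions to
smoothness are poles along a divisor of $X_0$. Their leading terms are
vector fields of negative degree, which can be controlled without
ampleness.

The use of limits of vector fields of negative degree goes back to Siu
\cite{Siu}. The thickening is modeled on Whitney jets and N\'eron's
dilatations. Triviality of the conormal bundle is essential, and we do
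not settle Question~\ref{q:siu} for the remaining Hermitian symmetric
spaces.

\subsection*{Notation and conventions}
Give the variables $x=(x_1,\dots,x_m)$ positive integral weights $w_i$.
A \emph{smooth weighted complete intersection} is a quotient
$S=\wh S/\C^*$, where
\[
\wh S=\{F_1=\dots=F_c=0\}\subset\C^m\setminus\{0\},
\]
the $F_k$ are homogeneous of degrees $e_k$ and have no linear terms,
their differentials are independent along $\wh S$, and $\C^*$ acts
freely on $\wh S$. We allow $c=0$. In a \emph{family}, the coefficients
of the $F_k$ are holomorphic in $t$ and these conditions hold for every
$t$. If $n=m-c-1\ge3$, then $\Pic S=\mathbb Z\,\OO_S(1)$, the section
ring of $\OO_S(1)$ is $\C[x]/(F_1,\dots,F_c)$, and
$K_S=\OO_S(\sum e_k-\sum w_i)$; see \cite[\S\S2--3]{PS}.

For a line bundle $L$ on a complex space $W$, let $\wh W$ be the
complement of the zero section in $L^{-1}$, and let $\epsilon$ be its
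Euler vector field. Sections of $L^j$ are the functions of degree $j$ on
$\wh W$. A vector field is a derivation of the structure sheaf; it has
degree $j$ if its bracket with $\epsilon$ satisfies
$[\epsilon,\xi]=j\xi$. We write $\K$ for the field of convergent Laurent
series in $t$, and shrink $\D$ whenever convenient.

\section{Limit and vector field preliminaries}\label{sec:prelim}

\subsection{The central fiber}

\begin{lemma}\label{lem:picard}
Suppose that $X_t$ is Fano of Picard number one for all $t\ne0$. There is
a line bundle $\LL$ on $\X$ restricting to the ample generator of
$\Pic X_t$ for $t\ne0$, and $L=\LL|_{X_0}$ has the following properties.
\begin{enumerate}
\item Every nonzero effective divisor on $X_0$ belongs to $|L^j|$ for
some $j\ge1$. In particular, every member of $|L|$ is prime.
\item There is an analytic subset $\Xi\subset X_0$ of codimension at
least two such that $L$ is big on every irreducible subvariety not
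contained in $\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^2(\X,\mathbb Z)=H^2(X_t,\mathbb Z)\simeq\mathbb Z$, and
$c_1(K_\X^{-1})$ is a positive multiple of a generator. The image of this
generator in the vector space $H^2(\X,\OO)$ is torsion, hence zero. This
gives $\LL$. By semicontinuity $L$ is big, so $X_0$ is Moishezon and its
cohomology has a Hodge decomposition. As $b_1(X_0)=0$, we obtain
$H^1(X_0,\OO)=0$ and $\Pic X_0=\mathbb ZL$. Bigness now implies (1).

Choose a modification $X'\to X_0$ with $X'$ projective. It is an
isomorphism outside some $\Xi\subset X_0$ of codimension at least two.
The image of a very ample divisor on $X'$ belongs to some $|L^j|$, and
by Hartogs' theorem this linear system embeds $X_0\setminus\Xi$. This
proves (2).
\end{proof}

From now on $\Y=\wh\X$ is formed with respect to $\LL$, and $Y_t$ is its
fiber over $t$. We put $\OO=\OO_\Y$ and $\Omega=\Omega^1_{\Y/\D}$, and
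$d$ denotes the differential relative to $\D$.

\subsection{Vector fields of negative degree}

The next lemma is an elementary relative of the characterizations of
projective space by Mori--Sumihiro \cite{MS} and Wahl \cite{Wahl}. We use
Seidenberg's theorems that, in characteristic zero, a derivation
preserves the reduced irreducible components and lifts to their
normalizations \cite{Sei1,Sei2}.

\begin{lemma}\label{lem:negative}
Let $W$ be a reduced irreducible compact complex space of positive
dimension with a big line bundle $L$. Let $\xi\ne0$ be a vector field on
$\wh W$ of degree $-j<0$. Then $j=1$, and there is a point $y\in\wh W$
such that $(\xi g)(y)=(\epsilon g)(y)$ for all $g\in\OO_{\wh W,y}$.
\end{lemma}

\begin{proof}
Negative powers of $L$ have no nonzero sections. Hence $\xi$ is
generically independent of $\epsilon$, and every section of $L^i$ is
killed by a power of $\xi$. Such a section is therefore a polynomial in
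the time parameter along each local integral curve of $\xi$. Choose $i$
so that $|L^i|$ is bimeromorphic onto its image. A general local integral
curve then maps into an algebraic curve in that image, so its projection
to $W$ lies in an irreducible compact curve $C$ with $e=L\cdot C>0$.

By homogeneity, $\xi$ is tangent to $\wh C$ on an open subset, hence
everywhere. Pass to the normalization, still denoted by $C$. The
projection of $\xi$ is a nonzero section of $T_C\otimes L^{-j}$, so
$C\simeq\PP^1$ and $\wh C=(\C^2\setminus\{0\})/\mu_e$. The lift of $\xi$
extends to $\C^2$, and its coefficients are homogeneous polynomials of
degree $1-je$. Thus $j=e=1$ and $\xi$ is a nonzero constant vector $v$.
It agrees with $\epsilon$ at the point $v\in\C^2\setminus\{0\}$, whose
image in $\wh W$ is the required point.
\end{proof}

\subsection{Coordinates and equations}

Consider sections $s_i\in H^0(\X,\LL^{w_i})$, for $1\le i\le m$, and
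homogeneous polynomials $F_1,\dots,F_c\in\K[x]$ of degrees $e_k$.
Introduce auxiliary variables $\lambda_i$ of weights $w_i$, and set
\[
\varphi_k(\lambda)=\sum_i\frac{\partial F_k}{\partial x_i}(s)\,\lambda_i.
\]
We impose the following conditions.
\begin{enumerate}
\item[(P1)] For $t\ne0$ the $F_k$ define a smooth weighted complete
intersection $S_t$, and $s:Y_t\to\wh S_t$ is an isomorphism.
\item[(P2)] The coefficients of the $\varphi_k$ are holomorphic on $\Y$,
and the locus $B\subset Y_0$ where these forms are dependent is not all
of $Y_0$.
\end{enumerate}
On $\Y\setminus B$, the common kernel $\mathcal T\subset\OO^m$ of the
$\varphi_k$ is a vector bundle of rank $n+1$, and
$ds:T_{\Y/\D}\to\mathcal T$ is invertible for $t\ne0$. Let $a\ge0$ be the
least integer for which
\begin{equation}\label{eq:iota}
\iota=t^a(ds)^{-1}:\mathcal T\longrightarrow T_{\Y/\D}
\end{equation}
is holomorphic on $\Y\setminus B$. If $a>0$, then $\iota$ is nonzero at a
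general point of $Y_0$. The last condition is
\begin{enumerate}
\item[(P3)] For every integer $\gamma\ge a$, the polynomials
$t^{-\gamma}F_k(s+t^\gamma\lambda)$ in $\lambda$ have holomorphic
coefficients on $\Y$.
\end{enumerate}
We call $(s,F)$ a \emph{presentation} if (P1)--(P3) hold.

\begin{lemma}\label{lem:ci}
In the situation of Theorem~\ref{thm:relative}, after a finite base
change there is a presentation in which the $F_k$ are the given equations
of $(S_t)$ and $s|_{Y_0}\not\equiv0$. If $B$ contains a divisor of $Y_0$,
then there are $h\in H^0(X_0,L)$ and $z\in\wh S_0$ with
\begin{equation}\label{eq:point}
s_i|_{Y_0}=z_ih^{w_i}\quad(1\le i\le m),\qquad B=\{h=0\}.
\end{equation}
\end{lemma}

\begin{proof}
For $j\le\max\{w_i,e_k\}$ choose a basis of $\pi_*\LL^j$; it restricts to
a basis of $H^0(X_t,\LL^j|_{X_t})$ for small $t\ne0$. Require of $s$ that
$F_k(s)=0$ for all $k$, and that the monomials in $s$ span all sections
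of degree at most $\max w_i$. These are polynomial equations and
inequations in the coordinates of $s$, with coefficients holomorphic in
$t$, and they are solvable for each small $t\ne0$. By the Nullstellensatz
they are solvable over $\overline\K$, hence, by Puiseux's theorem, over
$\K$ after a finite base change. For small $t\ne0$, a solution gives a
surjection from the section ring of $S_t$ onto that of $X_t$. The two
rings have the same Hilbert series, so (P1) holds.

After a further base change, $\rho=\min_i\ord_{X_0}(s_i)/w_i$ is an
integer. Replace $s_i$ by $t^{-\rho w_i}s_i$. Then $s$ is holomorphic,
is not identically zero on $Y_0$, and maps $Y_0$ into
$\wh S_0\cup\{0\}$. Thus $B=s^{-1}(0)$ if $c>0$, and $B=\emptyset$ if
$c=0$. This gives (P2), and (P3) is Taylor's formula.

Suppose that $B\supset\wh H$ for a prime divisor $H\subset X_0$, and put
$\delta=\min_i\ord_H(s_i|_{X_0})/w_i>0$. On a general disk in $Y_0$
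transverse to $\wh H$, with coordinate $\tau$, the points
$(\tau^{-\delta w_i}s_i)_i$ converge to a point of $\wh S_0$ as
$\tau\to0^+$. Its $i$-th coordinate vanishes unless $\delta w_i$ is an
integer, so it is fixed by $\exp(2\pi\sqrt{-1}\,\delta)$. The action is
free, hence $\delta$ is a positive integer. Thus, if
$h\in H^0(X_0,L^j)$ defines $H$, each $s_i|_{X_0}$ is divisible by
$h^{w_i}$. Lemma~\ref{lem:picard} forces $j=1$ and gives
\eqref{eq:point}.
\end{proof}

\begin{lemma}\label{lem:cubic}
Suppose that $X_t$ is a smooth cubic hypersurface of dimension $n\ge3$
for all $t\ne0$. There is a presentation by one cubic $F$, with all
weights equal to one and $s|_{Y_0}\not\equiv0$, such that:
\begin{enumerate}
\item the divisor of zeros of $\varphi|_{Y_0}$ is either zero or $\wh H$
for some $H\in|L|$;
\item if $a>0$, then for general $y\in Y_0$ there is
$v\in\mathcal T(y)$ such that $\iota(v)\ne0$ and the value at $y$ of
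$t^{-a}F(s+t^a\lambda)$ vanishes for all $\lambda\in\C v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be a basis of $\pi_*\LL$. Its members remain linearly independent
on $X_0$. Let $G$ be their cubic relation, normalized to have holomorphic
coefficients and a nonzero reduction $G_0$ modulo $t$. Put $F=t^{-j}G$,
where $j\ge0$ is the least vanishing order of the
$(\partial G/\partial x_i)(s)$ along $Y_0$. Then (P1) and (P2) hold.

The coefficients of $\varphi|_{Y_0}$ are sections of $L^2$. If they had a
common divisor in $|L^2|$, they would be constant multiples of one
section, and Euler's identity $\varphi(s)=0$ would give a linear relation
among the $s_i|_{X_0}$. This proves (1).

Set $Q(\lambda)=\sum_is_i(\partial G/\partial x_i)(\lambda)$, and denote
its polarization by the same letter. Then
\begin{equation}\label{eq:cubic-taylor}
t^{-\gamma}F(s+t^\gamma\lambda)
=\varphi(\lambda)+t^{\gamma-j}Q(\lambda)+t^{2\gamma-j}G(\lambda).
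\end{equation}
For general $y\in Y_0$ the quadratic form $Q_y$ is nonzero, because
$s(Y_0)$ spans $\C^m$. If $j>0$, all partial derivatives of $G_0$ vanish
on $s(Y_0)$, and hence so does $Q_y$. Since $Y_0$ is irreducible and its
image lies in no hyperplane,
\begin{equation}\label{eq:rank}
\operatorname{rank}Q_y\ge3\qquad\text{if }j>0.
\end{equation}
For a local section $v$ of $\mathcal T$, differentiating the coefficients
of $\varphi$ gives
\begin{equation}\label{eq:gauss}
\iota(v)\,\varphi=2t^{a-j}Q(v,\cdot).
\end{equation}
The left side is holomorphic. If $j>a$, the hyperplane $\mathcal T(y)$
would lie in the radical of $Q_y$, contrary to \eqref{eq:rank}. Thus
$j\le a$, and \eqref{eq:cubic-taylor} gives (P3).

If $j<a$, any $v\in\mathcal T(y)\setminus\ker\iota$ satisfies (2). If
$j=a>0$, then \eqref{eq:gauss} puts $\ker\iota$ in the radical of $Q_y$.
By \eqref{eq:rank}, it has codimension at least two in $\mathcal T(y)$,
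so it cannot contain $\mathcal T(y)\cap\{Q_y=0\}$. Choose $v$ in this
intersection and outside $\ker\iota$.
\end{proof}

\section{Linearizing a formal thickening}\label{sec:linear}

Fix a presentation and an integer $\gamma\ge a$, called the
\emph{exponent}. For $g\in\OO[\lambda]$ put
\[
\nabla g=t^\gamma dg-\sum_i\frac{\partial g}{\partial\lambda_i}\,ds_i
\in\Omega[\lambda],
\]
where $d$ acts on the coefficients. Define sheaves of rings on $\Y$ by
\begin{equation}\label{eq:jets}
\A_l=\{g\in\OO[\lambda]/(\lambda)^{l+1}:\nabla g\equiv0
\bmod(\lambda)^l\}\qquad(l\ge0).
\end{equation}
For $t\ne0$, their sections are the truncated expansions
$f(s+t^\gamma\lambda)$ of functions $f$ defined near $\wh S_t$ in $\C^m$.
We have $\A_0=\OO$, and $\A_1$ consists of the sums $g+P$, with $P$ linear
in $\lambda$, such that
\begin{equation}\label{eq:first}
t^\gamma dg=P(ds).
\end{equation}
The elements
\[
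x_i=s_i+t^\gamma\lambda_i,\qquad
u_k=t^{-\gamma}F_k(x)=\varphi_k+(\text{higher order terms})
\]
define sections of every $\A_l$.

\begin{lemma}\label{lem:jets}
Let $l\ge1$.
\begin{enumerate}
\item The kernel of $\A_l\to\A_{l-1}$ is the free $\OO$-module on the
monomials $\varphi^\alpha$ with $|\alpha|=l$.
\item If $\A_l\to\OO$ is surjective at a point, then at that point its
kernel is generated by the $u_k$, and $\A_l\to\A_{l-1}$ is surjective.
\item The map $\A_l\to\OO$ is surjective on $\Y\setminus B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel in (1) consists of the forms of degree $l$ in $\lambda$ whose
derivatives along the image of $ds$ vanish. Outside $B$, these are
exactly the sums $\sum f_\alpha\varphi^\alpha$, with unique holomorphic
$f_\alpha$. Since $B$ has codimension at least two in $\Y$, the
$f_\alpha$ extend across it. For (2), lift functions to $\A_l$, multiply
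the lifts by monomials in the $u_k$, and use (1) order by order.

Near a point outside $B$, renumber the coordinates so that $\mathcal T$
projects isomorphically onto the first $n+1$ of them. By
\eqref{eq:iota} there are holomorphic relative vector fields
$D_1,\dots,D_{n+1}$ with $D_is_j=t^\gamma\delta_{ij}$ for $j\le n+1$.
They commute and satisfy $t^\gamma dg=\sum_i(D_ig)\,ds_i$, as one checks
for $t\ne0$. Hence $\exp(\sum_{i\le n+1}\lambda_iD_i)g$ lifts a function
$g$ to all orders.
\end{proof}

Call $y\in Y_0$ a \emph{radial point} if there is $v\in\C^m$, with
$v_i=0$ whenever $w_i>1$, such that
\begin{equation}\label{eq:radial}
(\epsilon g)(y)=P(v)(y)\qquad\text{for all }g+P\in\A_{1,y}.
\end{equation}

\begin{proposition}\label{prop:criterion}
Suppose that $\A_l\to\OO$ is surjective for every $l$, and that either
$\gamma=0$ or there is a radial point. Then there is a graded automorphism
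$x\mapsto x'$ of $\K[x]$ such that the polynomials $F'_k$ defined by
$F'_k(x')=t^{-\gamma}F_k(x)$ give a family of smooth weighted complete
intersections, and $s'=x'(s)$ identifies $\X$ with this family near
$t=0$.
\end{proposition}

\begin{proof}
Let $y$ be a radial point, or any point of $Y_0$ if $\gamma=0$, and put
$A=\varprojlim_l\A_{l,y}$. This ring is complete for the filtration by
order in $\lambda$. By Lemma~\ref{lem:jets}, the associated graded ring
is the polynomial ring over $\OO_y$ on the classes of the $u_k$. Hence
$A$ is a regular local ring of dimension $n+2+c=m+1$, with
$A/(u_1,\dots,u_c)=\OO_y$. Let $\wh A$ be its completion and
$\mathfrak m$ the maximal ideal of $\wh A$. The derivations
\[
\xi_i=\frac{\partial}{\partial\lambda_i},\qquad
E=\epsilon+\sum_iw_i\lambda_i\xi_i
\]
commute with $\nabla$, so they act on $A$ and $\wh A$. They kill $t$, and
\begin{equation}\label{eq:relations}
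\xi_ix_j=t^\gamma\delta_{ij},\qquad Ex_j=w_jx_j.
\end{equation}
In particular $\C((t))[x]$ embeds in $\wh A[1/t]$. Set
$R=\wh A\cap\C((t))[x]$.

\emph{Step 1. There are homogeneous $x'_j\in\K[x]$ of degrees $w_j$ such
that $R=\C[[t]][x']$ and $\wh A$ is the completion of $R$ at
$\mathfrak m\cap R$.}

If $\gamma=0$, then \eqref{eq:relations} shows that $x'=x$ works.
Otherwise take $v$ as in \eqref{eq:radial}, and put
\[
D=\sum_iv_i\xi_i,\qquad \theta=E-D,\qquad \sigma_j=x_j-t^\gamma v_j.
\]
Then $\theta(\wh A)\subset\mathfrak m$ and $\theta\sigma_j=w_j\sigma_j$.
As in the Poincar\'e--Dulac normal form, the semisimple parts of $\theta$
on the algebras $\wh A/\mathfrak m^i$ define a derivation $\theta_s$ of
$\wh A$. It kills $t$ and satisfies $\theta_s\sigma_j=w_j\sigma_j$.
Complete $t$ to a regular system of parameters $t,\zeta_1,\dots,\zeta_m$
consisting of eigenvectors of $\theta_s$.

By \eqref{eq:relations} and the chain rule, the matrix
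$(\partial\sigma_j/\partial\zeta_i)|_{\zeta=0}$ is invertible over
$\C((t))$. Its $(j,i)$ entry vanishes unless $\zeta_i$ has eigenvalue
$w_j$. After renumbering, $\zeta_j$ therefore has eigenvalue $w_j$ for
every $j$. Since the weights are positive, $\sigma_j=b_j(\zeta)$ for a
homogeneous polynomial $b_j$ of degree $w_j$ over $\C[[t]]$. The graded
map $b$ has invertible linear part over $\C((t))$, so it is a polynomial
automorphism over that field. Consequently $R=\C[[t]][\zeta]$.

The derivation $D$ preserves $R$ and is locally nilpotent on it. Thus
$\exp D$ is an automorphism of $R$. It sends $\sigma$ to $x$, hence
$\zeta$ to $x'=b^{-1}(x)$, and so $R=\C[[t]][x']$. Finally, discard all
positive powers of $t$ from the coefficients of the polynomials
$x'_j(x)$. This changes $x'_j$ by an element of $tR$. By Nakayama's lemma
in each degree, the new elements still generate $R$, and they belong to
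$\K[x]$.

\emph{Step 2. The new coordinates embed the whole family.}

Since $u_k\in R$, the coefficients of $F'_k$ lie in $\K\cap\C[[t]]$ and
are holomorphic. The functions $s'_j=x'_j(s)$ can have poles only along
the irreducible divisor $Y_0$. They belong to the completion of $\OO_y$,
so they are holomorphic at $y$, and hence everywhere.

Let $\E$ be the sheaf of linear forms $P\in\OO[\lambda]$ with
$P(ds)\in t^\gamma\Omega$. The surjectivity of $\A_1\to\OO$ and
Lemma~\ref{lem:jets} give an exact sequence
\begin{equation}\label{eq:conormal}
0\longrightarrow\bigoplus_k\OO\varphi_k\longrightarrow\E
\xrightarrow{\ P\mapsto t^{-\gamma}P(ds)\ }\Omega\longrightarrow0.
\end{equation}
Thus $\E$ is locally free of rank $m$. Let $P_j$ be the linear part of
$x'_j(s+t^\gamma\lambda)$. These are meromorphic sections of $\E$ which
form a frame for $t\ne0$. Taking the linear part is a derivation
$A\to\E_y$ which kills $t$ and whose image generates $\E_y$. After
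completion, Step~1 shows that the $P_j$ are holomorphic and form a frame
at $y$. As $Y_0$ is irreducible, they have no poles, and their determinant
has no zeros, anywhere on $\Y$.

The image of $P_j$ in $\Omega$ is $ds'_j$, and
$\varphi_k=\sum_j(\partial F'_k/\partial x'_j)(s')P_j$. By
\eqref{eq:conormal}, $s'$ is therefore an immersion on every $Y_t$, and
the $dF'_k$ are independent along its image. Moreover $s'$ has no zeros,
because $ds'(\epsilon)=(w_js'_j)_j$. Hence
\[
(s',t):\Y\longrightarrow\Y'=\{F'=0\}\subset(\C^m\setminus\{0\})\times\D
\]
is an equivariant local biholomorphism. It is bijective for $t\ne0$. It
is thus injective, since disjoint neighborhoods of two points with the
same image would have images overlapping over some $t\ne0$. The image of
$Y_0$ is open in $Y'_0$, and it is closed because $X_0$ is compact.
Finally, $Y'_0$ is connected, being cut out by $c\le m-2$ homogeneous
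equations. So $\Y\simeq\Y'$, the action on $\Y'$ is free, and passing to
the quotients proves the assertion.
\end{proof}

\section{Constructing the thickening and a radial point}\label{sec:construct}

In this section $(s,F)$ is the presentation of Lemma~\ref{lem:ci}, the
\emph{complete intersection case}, or that of Lemma~\ref{lem:cubic}, the
\emph{cubic case}.

\subsection{Polar parts of the obstruction}

\begin{lemma}\label{lem:polar}
Fix $\gamma\ge a$ and $l\ge1$. Suppose that $\A_{l-1}\to\OO$ is surjective
but $\A_l\to\A_{l-1}$ is not. Then $l=1$. Moreover, for some exponent
$\gamma'>\gamma$, the map $\A_1\to\OO$ is surjective and there is a radial
point.
\end{lemma}

\begin{proof}
\emph{Step 1. The obstruction is a pole along a divisor.}
Represent a germ $g$ of $\A_{l-1}$ by a polynomial of degree less than
$l$. The obstruction to lifting it is the class of $\nabla g$ in the
cokernel of the $\OO$-linear map
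$P\mapsto\sum_i(\partial P/\partial\lambda_i)\,ds_i$, from forms of degree
$l$ to $\Omega$-valued forms of degree $l-1$. By Lemma~\ref{lem:jets},
this class is supported in $B$, so it is killed by a power of $t$. The
$t$-power torsion of the cokernel is coherent and $\C^*$-equivariant, and
$X_0$ is compact. Hence there is a least integer $q\ge1$ such that, for
every germ $g$ at every point of $Y_0$, there is a form $P_g$ of degree
$l$ with
\[
t^qg+P_g\in\A_l.
\]
Locally outside $B$, compare this element with $t^q$ times a lift of $g$.
Lemma~\ref{lem:jets} gives
\begin{equation}\label{eq:coefficients}
P_g|_{Y_0}=\sum_{|\alpha|=l}f_\alpha(g)\,\varphi^\alpha,
\end{equation}
with $f_\alpha(g)$ holomorphic outside $B$. Another choice of $P_g$
changes the $f_\alpha(g)$ by holomorphic germs. If they were all
holomorphic, we could make $P_g$ divisible by $t$ and lift $t^{q-1}g$. By
the minimality of $q$, some $f_\alpha(g)$ is not holomorphic. We fix this
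multi-index $\alpha$. By Hartogs' theorem, $B$ contains a divisor of
$Y_0$. In both cases this divisor is unique and has the form
$\wh H=\{h=0\}$, with $h\in H^0(X_0,L)$.

Write $e\cdot\alpha=\sum_ke_k\alpha_k$. In the cubic case,
Lemma~\ref{lem:cubic}(1) bounds the pole order of $f_\alpha(g)$ by
$l=e\cdot\alpha-2l$. In the complete intersection case, take $z$ as in
\eqref{eq:point}, and choose $v^{(1)},\dots,v^{(c)}\in\C^m$ dual to the
differentials of the $F_k|_{t=0}$ at $z$. The substitution
\begin{equation}\label{eq:substitution}
\lambda_i=h^{w_i}\sum_k\tau_kv^{(k)}_i
\end{equation}
turns $\varphi_k|_{Y_0}$ into $h^{e_k}\tau_k$, and makes $P_g|_{Y_0}$
divisible by $h^l$. By \eqref{eq:coefficients}, the pole order of
$f_\alpha(g)$ is at most $e\cdot\alpha-l$.

\emph{Step 2. The leading polar coefficient is a vector field.}
Let $p\ge1$ be the largest pole order of $f_\alpha(g)$, over all germs at
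all points, and set
\[
\eta(g)=\bigl(h^pf_\alpha(g)\bigr)|_{\wh H}.
\]
This is a well-defined nonzero map $\A_{l-1}\to\OO_{\wh H}$. If $g,g'$
have constant terms $g_0,g'_0$, then
$t^{-q}(t^qg+P_g)(t^qg'+P_{g'})$ is holomorphic modulo $(\lambda)^{l+1}$
and lifts $t^qgg'$. Its part of degree $l$ is congruent to
$g_0P_{g'}+g'_0P_g$ modulo $t$. Thus $\eta$ is a derivation. It kills
every germ which lifts to $\A_l$, in particular $t$ and the $u_k$. By
Lemma~\ref{lem:jets}(2) it descends to a derivation
$\OO_{Y_0}\to\OO_{\wh H}$. The construction is $\C^*$-equivariant, so
\[
\deg\eta=p-e\cdot\alpha\le-l,
\]
and $\deg\eta\le-2l$ in the cubic case.

By Lemma~\ref{lem:picard}, $H$ is prime and $L|_H$ is big. If
$\deg\eta\le-2$, then $\eta(h)$ is a section of a negative power of
$L|_H$, hence zero. So $\eta$ is a vector field on $\wh H$, contrary to
Lemma~\ref{lem:negative}. Therefore $\deg\eta=-1$. It follows that $l=1$,
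that we are in the complete intersection case, and that $p=e_k-1$ for the
index $k$ corresponding to $\alpha$.

\emph{Step 3. The radial point.}
Put $\gamma'=\gamma+q$. By \eqref{eq:first}, the elements $g+P_g$ are
exactly the first-order lifts of $g$ for the exponent $\gamma'$. In
particular, every function has such a lift. Let $v$ be obtained from
$v^{(k)}$ by replacing the coordinates of weight greater than one by
zero. Then \eqref{eq:substitution} gives
\begin{equation}\label{eq:eta}
\eta(g)=P_g(v)|_{\wh H}.
\end{equation}
We check that $\eta$ is tangent to $\wh H$. Choose $i$ with $z_i\ne0$ and
$w=w_i$ as small as possible. Extend $h$ locally to $\Y$ and write
$s_i=z_ih^w+tg$. Both $s_i+t^{\gamma'}\lambda_i$ and
$z_i(h+P_h)^w+t(g+P_g)$ lift $s_i$ to first order. Hence, on $Y_0$,
\[
wz_ih^{w-1}P_h\in\sum_j\OO_{Y_0}\varphi_j.
\]
The equations have no linear terms, so by \eqref{eq:point} every
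$\varphi_j|_{Y_0}$ is divisible by $h^w$. Thus $P_h$ vanishes on $\wh H$,
and $\eta(h)=0$. Lemma~\ref{lem:negative} now applies to $\eta$, and by
\eqref{eq:eta} the point it provides is radial.
\end{proof}

\subsection{Vector fields along the fibers of the limit map}

\begin{lemma}\label{lem:vertical}
Suppose that $\gamma=a>0$ and that $\A_l\to\OO$ is surjective for every
$l$. Then there is a radial point.
\end{lemma}

\begin{proof}
Choose a general point $y_1\in Y_0\setminus B$. Then $z=s(y_1)\ne0$, the
map $s|_{Y_0}$ has constant rank near $y_1$, and $y_1$ does not lie over
$\Xi$.

In the complete intersection case, choose $v\in T_z\wh S_0$ with
$\iota(v)\ne0$ at $y_1$. Let $W\subset X_0$ be the closure of the
component, through the image of $y_1$, of the corresponding fiber of
$X_0\dashrightarrow S_0$. On $\wh W\setminus s^{-1}(0)$ we have
$s_i=z_ih^{w_i}$ for a function $h$ of degree one. This function is
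meromorphic on $\wh W$ and integral over $\OO_{\wh W}$. The vector
$v(h)=(h^{w_i-1}v_i)_i$ is tangent to $\wh S_0$ at $(z_ih^{w_i})_i$, so
we may set
\[
\xi=\iota(v(h))\qquad\text{on }\wh W\setminus s^{-1}(0).
\]
This field has degree $-1$, and $ds(\xi)=t^av(h)=0$ on $Y_0$. It is
therefore tangent to $\wh W$ and kills $h$. As $\epsilon h=h$, the
vectors $\xi$ and $\epsilon$ are independent at $y_1$, so $\dim W>0$. For
a germ $g+P$ of $\A_1$ at any point of $\wh W$, including a zero of $s$,
equation \eqref{eq:first} gives
\[
\xi g=P(v(h)).
\]
Every function has such a lift, so $\xi$ is a derivation of
$\OO_{\wh W}[h]$. This algebra defines the cone over a finite
modification of $W$, on which $L$ is big. Lemma~\ref{lem:negative} gives
a point of that cone where $\xi=\epsilon$. At this point
$h=\epsilon h=\xi h=0$, so $v(h)$ is supported in weight one. Its image
in $Y_0$ is a radial point.

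In the cubic case, choose $v$ at $y_1$ as in Lemma~\ref{lem:cubic}(2),
and put $D=\sum_iv_i\,\partial/\partial\lambda_i$. Let $Z\subset Y_0$ be
the subspace defined by the constant terms of the $D^iu$, $i\ge1$. It is
$\C^*$-invariant and contains $y_1$. For $y\in Z$, the quotient of
$\varprojlim_l\A_{l,y}$ by the $D$-stable ideal $(t,u,Du,D^2u,\dots)$ is
$\OO_{Z,y}$. Thus $D$ induces a vector field $\xi$ on $Z$, of degree $-1$,
given by $\xi g=P(v)$ for $g+P\in\A_1$. It preserves each reduced
irreducible component $\wh W$ through $y_1$. At $y_1$ it equals
$\iota(v)\ne0$ and kills $s$, so it is independent of $\epsilon$. Again
$\dim W>0$ and $L|_W$ is big, and Lemma~\ref{lem:negative} gives a radial
point.
\end{proof}

\subsection{Selection of the exponent}

\begin{proposition}\label{prop:construction}
In both cases there is an exponent $\gamma\ge a$ satisfying the
hypotheses of Proposition~\ref{prop:criterion}.
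\end{proposition}

\begin{proof}
By Lemma~\ref{lem:polar} and induction on $l$, if $\A_1\to\OO$ is
surjective for some exponent, then so is every $\A_l\to\OO$ for that
exponent. If $\A_1\to\OO$ is surjective for the exponent $a$, take
$\gamma=a$; then either $\gamma=0$ or Lemma~\ref{lem:vertical} applies.
Otherwise take the larger exponent supplied by Lemma~\ref{lem:polar}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
A finite base change does not alter the central fibers. By
Lemma~\ref{lem:ci} and Propositions~\ref{prop:construction}
and~\ref{prop:criterion}, we may therefore assume that $\X$ is a family
of smooth weighted complete intersections, obtained from $(S_t)$ for
$t\ne0$ by a graded automorphism of $\K[x]$. This is the first assertion.

Suppose that all weights equal one. For projective spaces and quadrics
there is nothing more to prove. In every other case, Benoist's theorem
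\cite[Th\'eor\`eme~2.1 and Lemme~2.2]{Benoist} states that a projective
equivalence between the generic fibers of two families of smooth complete
intersections over a discrete valuation ring extends to an equivalence of
the families. Applying it over $\C\{t\}$ gives $X_0\simeq S_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $S$ is not Fano, then $K_S$ is trivial or ample, and
\cite[Theorem~1.2]{Li} applies. If $S$ is Fano, then $X_0$ is a smooth
weighted complete intersection by Theorem~\ref{thm:relative}. By
\cite[Theorem~1.3]{PS}, such a manifold of dimension at least three is a
projective space, is a quadric, or has a finite automorphism group. In
the first two cases $H^1(X_0,T_{X_0})=0$, so $X_0$ is isomorphic to the
nearby fibers.

In the last case $H^0(X_0,T_{X_0})=0$, so multiplication by $t$ is
injective on $R^1\pi_*T_{\X/\D}$. The family is locally trivial away from
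$0$ by the Fischer--Grauert theorem. Its Kodaira--Spencer class is thus
killed by a power of $t$, and hence vanishes. Therefore
$\partial/\partial t$ lifts to a holomorphic vector field near $X_0$,
whose flow identifies $X_0$ with $X_t\simeq S$ for small $t\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
Theorem~\ref{thm:main} covers $n\ge3$, and \cite[Theorem~1.2]{Li} covers
curves and surfaces with $\kappa\ge0$. The case of $\PP^1$ is clear, and
that of $\PP^2$ is contained in \cite{Siu}. The remaining complete
intersections are the surfaces of Example~\ref{ex:surfaces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Any two points of the base are joined by a chain of holomorphic disks, so
we may assume that the base is a disk and that $X_{t_1}$ is a cubic. As
in the proof of Lemma~\ref{lem:picard}, $\OO_{X_{t_1}}(1)$ extends to a
line bundle $\LL$ on $\X$. Since $H^1(X_{t_1},\OO(j))=0$ for all $j$, a
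basis $s$ of $\pi_*\LL$ restricts to homogeneous coordinates on
$X_{t_1}$, and the kernel of
$\operatorname{Sym}^3\pi_*\LL\to\pi_*\LL^3$ is generated by one cubic $G$
which restricts to the equation of $X_{t_1}$.

The set of $t$ for which $\{G_t=0\}$ is singular, or $s$ does not define
an immersion of $X_t$, is analytic and misses $t_1$. It is therefore
discrete. Outside this set, $X_t$ is an unramified cover of a smooth
cubic, hence is isomorphic to it by simple connectedness. On a small disk
around each remaining point, Lemma~\ref{lem:cubic} and
Propositions~\ref{prop:construction} and~\ref{prop:criterion} show that
the central fiber is a smooth cubic as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Benoist} O.~Benoist, \emph{S\'eparation et propri\'et\'e de
Deligne--Mumford des champs de modules d'intersections compl\`etes
lisses}, J. Lond. Math. Soc. (2) \textbf{87} (2013), 138--156;
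arXiv:1111.1582.

\bibitem{Fujita} T.~Fujita, \emph{Classification theories of polarized
varieties}, London Math. Soc. Lecture Note Ser. 155, Cambridge Univ.
Press, 1990.

\bibitem{Hwang} J.-M.~Hwang, \emph{Nondeformability of the complex
hyperquadric}, Invent. Math. \textbf{120} (1995), 317--338.

\bibitem{HM1} J.-M.~Hwang and N.~Mok, \emph{Rigidity of irreducible
Hermitian symmetric spaces of the compact type under K\"ahler
deformation}, Invent. Math. \textbf{131} (1998), 393--418.

\bibitem{HM2} J.-M.~Hwang and N.~Mok, \emph{Prolongations of infinitesimal
linear automorphisms of projective varieties and rigidity of rational
homogeneous spaces of Picard number 1 under K\"ahler deformation},
Invent. Math. \textbf{160} (2005), 591--645.

\bibitem{Li} M.-L.~Li, \emph{Nondeformability of Moishezon manifolds with
nonnegative Kodaira dimension}, arXiv:2609.23538.

\bibitem{Mori} S.~Mori, \emph{On a generalization of complete
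intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem{MS} S.~Mori and H.~Sumihiro, \emph{On Hartshorne's conjecture},
J. Math. Kyoto Univ. \textbf{18} (1978), 523--533.

\bibitem{Nakamura} I.~Nakamura, \emph{Moishezon threefolds homeomorphic to
a cubic hypersurface in $\PP^4$}, J. Algebraic Geom. \textbf{5} (1996),
537--569.

\bibitem{OS} J.~C.~Ottem and S.~Schreieder, \emph{On deformations of
quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135}
(2020), 140--158.

\bibitem{PS} V.~Przyjalkowski and C.~Shramov, \emph{Automorphisms of
weighted complete intersections}, Proc. Steklov Inst. Math. \textbf{307}
(2019), 198--209; arXiv:1905.12574.

\bibitem{RW} S.~Rao and K.~Wang, \emph{On biholomorphic and bimeromorphic
rigidities of compact complex manifolds}, arXiv:2612.32235.

\bibitem{Sei1} A.~Seidenberg, \emph{Derivations and integral closure},
Pacific J. Math. \textbf{16} (1966), 167--173.

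\bibitem{Sei2} A.~Seidenberg, \emph{Differential ideals in rings of
finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\bibitem{Siu} Y.-T.~Siu, \emph{Nondeformability of the complex projective
space}, J. Reine Angew. Math. \textbf{399} (1989), 208--219; errata,
\textbf{431} (1992), 65--74.

\bibitem{Wahl} J.~M.~Wahl, \emph{A cohomological characterization of
$\PP^n$}, Invent. Math. \textbf{72} (1983), 315--322.

\end{thebibliography}

\end{document}
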